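\documentclass[11pt,reqno]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\mmse}{\operatorname{mmse}}

\begin{document}

\title{The local eigenvalue statistics of products of random permutation and deterministic unitary matrices}
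\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U_n$ be any deterministic $n\times n$ unitary matrix, let $\Pi$ be a uniform permutation matrix, and let $D$ be an independent diagonal matrix of independent uniform phases. We prove that the rescaled eigenvalues of $D\Pi U_n$ converge to the sine process if and only if
\[
\Delta(U_n):=n-\sum_{i,j}|(U_n)_{ij}|^4\longrightarrow\infty .
\]
When $\Delta(U_n)\ge\delta n$, the phases are not needed: a typical matrix $\Pi U_n$ has sine statistics and Gaussian eigenvectors around a typical point of the circle. This covers randomly permuted Fourier and Hadamard matrices. As a consequence, we prove the random matrix conjecture for randomly wired directed quantum graphs, including those of bounded degree, and determine exactly when it holds.
\end{abstract}

\section{Introduction}

Let $V$ be an $n\times n$ unitary matrix. Its eigenvalues, seen on the scale of their mean spacing, form the periodic point configuration
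\[
\Xi(V):=\{\lambda\in\R:\ e^{i\lambda/n}\text{ is an eigenvalue of }V\},
\]
counted with multiplicity. For Haar distributed $V$, a theorem of Dyson says that $\Xi(V)$ converges in law to the sine process $\Sine$, the determinantal process with kernel $\sin((\lambda-\lambda')/2)/(\pi(\lambda-\lambda'))$; see \cite{mehta}.

Bohigas, Giannoni and Schmit \cite{bgs} conjectured that random matrix statistics govern the spectra of chaotic quantum systems. Kottos and Smilansky \cite{ks} proposed quantum graphs as a test case. For a directed quantum graph, the problem leads to the ensemble $DV$, where $V$ is a fixed unitary matrix and $D$ is diagonal with independent uniform phases \cite{tanner,pzk}. Tanner \cite{tanner} conjectured that this ensemble has the statistics of a Haar matrix when the spectral gap of the Markov matrix $(|V_{ij}|^2)$ closes more slowly than $1/n$. The conjectures for graphs are supported by periodic orbit expansions \cite{bsw} and by nonrigorous supersymmetric calculations \cite{ga,pw}. Star graphs show that some mixing condition is needed \cite{bk}.

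The nearest rigorous results concern adjacency matrices of random regular graphs. Bulk universality was proved for polynomially growing degrees in \cite{bhky}, and for polylogarithmic degrees by Bourgade and Huang \cite{bh}. The case of fixed degree was settled very recently by OpenAI \cite{oa1} and by He, Huang and Wang \cite{hhw}, and weak diagonal disorder was added in \cite{oa2}.

Here we consider $V=\Pi U_n$, where $U_n$ is an arbitrary deterministic unitary matrix and $\Pi$ is a uniform permutation matrix. The matrix $U_n$ may be dense, sparse or a mixture of the two, so the theorems on regular graphs do not apply. The global spectral theory of such products is part of asymptotic freeness \cite{af,male}. For $U_n=\mathbf I_n$ the local limit is known, and it is a superposition of lattices \cite{nn}. To our knowledge, convergence to $\Sine$ was open even for the Fourier matrix, with or without the phases.

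Our setting is motivated by the work of Shi, Yu and Yu \cite{syy} on the smallest singular value of a random combinatorial matrix times a deterministic one. They handle an arbitrary deterministic factor through a symmetry: random permutations and swaps preserve the law, so a distinguished direction can be exchanged for an average one. We use a similar symmetry of the scattering matrix of a few random coordinates. The deterministic factor then enters through the single number
\[
\Delta(U):=n-\sum_{i,j=1}^n|U_{ij}|^4=\sum_{i,j=1}^n|U_{ij}|^2(1-|U_{ij}|^2),
\]
which vanishes exactly when $U$ has one nonzero entry in each row.

In the first theorem, the only randomness in the matrix is the permutation.

\begin{theorem}\label{thm:perm}
Fix $\delta>0$, and let $U_n$ be unitary matrices with $\Delta(U_n)\ge\delta n$. Let $\Pi$ be a uniform permutation matrix, and let $z$ be an independent uniform point of the unit circle. Then the conditional law of $\Xi(z\Pi U_n)$ given $\Pi$ converges in probability to the law of $\Sine$.

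Moreover, fix $m$ and let $u_1,\dots,u_m$ be orthonormal eigenvectors of $z\Pi U_n$ for the $m$ eigenvalues nearest to $1$, taken from any eigenbasis of $\Pi U_n$. Then the empirical distribution of the $n$ vectors $\sqrt n\,(u_1(v),\dots,u_m(v))$, $v\in[n]$, converges in probability to the standard Gaussian law on $\C^m$.
\end{theorem}

\begin{remark}
The variable $z$ only selects the point at which the spectrum is observed. In particular, the empirical distribution of the rescaled gaps of $\Pi U_n$ converges in probability to the gap distribution of $\Sine$. Every Fourier or Hadamard matrix, normalized to be unitary, has $\Delta=n-1$.
\end{remark}

With random phases, we obtain the exact threshold.

\begin{theorem}\label{thm:sharp}
Let $U_n$ be any unitary matrices. Let $\Pi$ be a uniform permutation matrix, and let $D$ be an independent diagonal matrix whose diagonal entries are independent and uniform on the unit circle. Then
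\[
\Xi(D\Pi U_n)\ \text{converges in law to }\Sine
\quad\Longleftrightarrow\quad
\Delta(U_n)\to\infty .
\]
In that case the conditional law given $\Pi$ also converges, in probability.
\end{theorem}

\begin{remark}
The condition $\Delta(U_n)\to\infty$ is the analogue of Tanner's criterion for a random wiring. Indeed, if $M=(|U_{ij}|^2)$ and $x$ has coordinate sum zero, then
\[
\E\|M\Pi x\|_2^2=\Big(1-\frac{\Delta(U)}{n-1}\Big)\|x\|_2^2 .
\]
So the condition says that the mean classical relaxation rate is much larger than $1/n$. Two examples show how little scattering is needed.
\begin{enumerate}
\item Let $U_n$ be the direct sum of $r_n$ plane rotations by $\pi/4$ and an identity matrix. Then $\Delta(U_n)=r_n$, and any $r_n\to\infty$ gives $\Sine$.
\item Let $U_n$ be the direct sum of $n/2$ plane rotations by an angle $\theta_n\in[0,\pi/4]$. Then $\Delta(U_n)=\frac n2\sin^2 2\theta_n$, and the limit is $\Sine$ exactly when $\sqrt n\,\theta_n\to\infty$.
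\end{enumerate}
Our theorems cover a proportion $1-o(1)$ of all permutations. They do not prove Tanner's conjecture for a prescribed wiring, and they do not treat graphs with time reversal symmetry.
\end{remark}

\subsection{An application: level statistics of directed quantum graphs}

Take finitely many vertices. Give vertex $p$ the same number $d_p$ of incoming and outgoing half-bonds, and a unitary $d_p\times d_p$ scattering matrix. Let $U_n$ be the direct sum of these matrices, where $n=\sum_pd_p$. Join outgoing to incoming half-bonds by a uniform permutation $\Pi$. Give the bonds independent lengths $L_1,\dots,L_n$, drawn from a fixed density supported in a compact subset of $(0,\infty)$. Put $L=\operatorname{diag}(L_v)$ and $\mathcal L=\sum_vL_v$. The spectrum of the resulting quantum graph is
\[
\operatorname{Spec}=\{\kappa\in\R:\ \det(1-e^{i\kappa L}\Pi U_n)=0\}.
\]
For a given graph, let $\mathcal Q_n$ be the limit as $K\to\infty$ of the law of $\mathcal L\cdot(\operatorname{Spec}-\kappa)$, with $\kappa$ uniform in $[0,K]$. Thus $\mathcal Q_n$ describes the high energy level statistics of that one graph.

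\begin{corollary}
The law $\mathcal Q_n$ converges in probability to the law of $\Sine$ if and only if $\Delta(U_n)\to\infty$.
\end{corollary}

\begin{proof}
The lengths are almost surely rationally independent, so $e^{i\kappa L}$ equidistributes on the torus, as in \cite{bg}. Hence $\mathcal Q_n$ exists, is translation invariant, and is the conditional law given $(\Pi,L)$ of
\[
\Xi':=\{\lambda:\ \det(1-A_\lambda)=0\},\qquad A_\lambda:=e^{i\lambda\tilde L/n}D\Pi U_n,\quad \tilde L:=nL/\mathcal L .
\]
We compare $\Xi'$ with $-\Xi(A_0)$; see \cite{bw} for a related comparison. The points of $\Xi(A_\lambda)$ move along analytic curves. Their speeds are $\langle u,\tilde Lu\rangle$, with $u$ a unit eigenvector, and so lie between two positive constants. The set $\Xi'$ consists of the times at which a curve crosses $0$.

Fix $R$, and let $P_\lambda$ be the spectral projection of $A_\lambda$ for the points in $[-R,R]$. For fixed $\lambda$, the matrix $A_\lambda$ has the law of $A_0$ and is independent of $L$. Therefore
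\[
\E\big(\|P_\lambda(L-\E L)P_\lambda\|_{\HS}^2\,\big|\,A_\lambda\big)=\operatorname{Var}(L_1)\sum_v(P_\lambda)_{vv}^2 .
\]
This tends to $0$ in probability by \eqref{eq:avg} and Lemma \ref{lem:moment} below. Since $\mathcal L/n\to\E L_1$, bounded convergence gives $\E\int_{-R}^R\|P_\lambda(\tilde L-1)P_\lambda\|\,d\lambda\to0$. So, on bounded sets, the curves are within $o(1)$ of lines of slope one, and $\Xi'$ is within $o(1)$ of $-\Xi(A_0)$. The sine process is symmetric under reflection. The claim now follows from Theorem \ref{thm:sharp} and Lemma \ref{lem:ergodic}.
\end{proof}

\begin{remark}
The corollary applies to random $d$-regular directed graphs for every fixed $d\ge2$, with any fixed vertex scattering matrix that has two nonzero entries in some row.
\end{remark}

\subsection{Outline of the proof}

We study the Schur complement $T_I$ of $z\Pi U_n$ on $k$ random coordinates $I$. Swapping two rows inside $I$ preserves the law of the matrix and swaps two rows of $T_I$. As in \cite{syy}, this symmetry replaces a special quantity by an average: a diagonal entry of $T_I$ has the law of an off-diagonal one, which is controlled by a Hilbert--Schmidt norm. We obtain a local law down to the mean spacing, for every $U_n$.

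Next we show that the eigenvectors are Gaussian. This step adapts the entropy method that Backhausz and Szegedy \cite{bs} developed for regular graphs. We bound the entropy by comparing estimators, in the spirit of \cite{vg}. Gaussian eigenvectors make the limiting law of $T_I$ invariant under unitary conjugation. The conjugates of one swap generate a group containing $SU(k)$, so $T_I$ is Haar distributed up to a phase. We then recover the spectrum from $T_I$ by sampling the inverse, an idea of Tao and Vu \cite{tv}. For Haar matrices, these Schur complements and their relation to $\Sine$ appear in \cite{neretin,bo}. Transpositions are also the main tool of \cite{hh}, at the global scale.

For Theorem \ref{thm:sharp}, we eliminate the bonds one at a time and show that $\Delta$ is nearly conserved. Once the dimension is comparable to $\Delta$, Theorem \ref{thm:perm} applies. If $\Delta$ is bounded, a long cycle of the permutation produces an oscillation in the spectrum that $\Sine$ does not have.

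\subsection{Organization}

Section \ref{sec:pre} fixes notation and records the standard facts that we need. Theorem \ref{thm:perm} is proved in Section \ref{sec:swap}, and Theorem \ref{thm:sharp} in Section \ref{sec:elim}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

We write $U=U_n$ and $A=\Pi U$, where $\Pi e_j=e_{\sigma(j)}$ and $\sigma$ is a uniform permutation of $[n]=\{1,\dots,n\}$. Identity matrices are usually written as $1$. The symbols $\|\cdot\|$ and $\|\cdot\|_{\HS}$ stand for the operator and Hilbert--Schmidt norms. Subscripts such as $x_I$ and $V_{IJ}$ denote subvectors and submatrices. The letter $C$ denotes absolute constants.

Let $\gamma$ be the standard Gaussian law on $\C$, with $\int|x|^2d\gamma=1$. For $x\in\C^n$, let $\mu_x$ be the empirical distribution of its coordinates. Convergence in the Wasserstein distance $W_2$ is weak convergence together with convergence of second moments.

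Choose an orthonormal eigenbasis $(u_\alpha)$ of $A$ as a function of $A$, and put $g_\alpha=\sqrt n\,u_\alpha$. With $z$ uniform on the unit circle, write
\[
zAu_\alpha=e^{i\lambda_\alpha/n}u_\alpha,\qquad\lambda_\alpha\in(-\pi n,\pi n],
\]
and relabel so that $|\lambda_1|\le|\lambda_2|\le\cdots$. Integration over $z$ gives, for nonnegative functions $\phi$ and $W$,
\begin{equation}\label{eq:avg}
\E\sum_\alpha\phi(\lambda_\alpha)W(g_\alpha)=\frac1{2\pi}\int_{-\pi n}^{\pi n}\phi(\lambda)\,d\lambda\cdot\frac1n\E\sum_\alpha W(g_\alpha).
\end{equation}
Note that $D\Pi U$ has the law of $z\Pi(DU)$, and that $\Delta(DU)=\Delta(U)$. Hence an estimate for $z\Pi U$ that is uniform in $U$ also holds for $D\Pi U$.

\subsection{The sine process}

For a point configuration $\Xi$, put $\Xi[f]=\sum_{\lambda\in\Xi}f(\lambda)$. Convergence in law of point processes is equivalent to convergence in law of $\Xi[f]$ for every $f\in C_c(\R)$. The process $\Sine$ is ergodic under translations \cite{sosh}. Its first two correlation functions give
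\begin{equation}\label{eq:sinevar}
\E\,\Sine[f]=\frac1{2\pi}\int f,\qquad \operatorname{Var}\Sine[f]\le\frac1{2\pi}\int|f|^2 .
\end{equation}

\begin{lemma}\label{lem:ergodic}
Let $\mathcal Q_n$ be random, translation invariant laws of point processes on $\R$. If $\E\mathcal Q_n$ converges to the law of $\Sine$, then so does $\mathcal Q_n$, in probability.
\end{lemma}

\begin{proof}
The sequence $\mathcal Q_n$ is tight because its means are. Any limit in law is a random translation invariant law whose mean is the law of $\Sine$. An ergodic law is extreme among invariant laws, so this limit equals its mean almost surely.
\end{proof}

\subsection{Schur complements}

For a matrix $V$ and an index set $I$ such that $1-V_{I^cI^c}$ is invertible, define
\[
T_I(V):=V_{II}+V_{II^c}(1-V_{I^cI^c})^{-1}V_{I^cI}.
\]
In all our applications the required inverses exist almost surely.

\begin{lemma}\label{lem:schur}
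The following hold whenever both sides are defined.
\begin{enumerate}
\item If $V$ is a contraction, so is $T_I(V)$. If $V$ is unitary, so is $T_I(V)$.
\item $((1-V)^{-1})_{II}=(1-T_I(V))^{-1}$.
\item $T_I(T_J(V))=T_I(V)$ for $I\subset J$.
\item If $\tau$ is the matrix of a swap of two elements of $I$, then $T_I(\tau V)=\tau T_I(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $a\in\C^I$, let $x$ solve $x_I=a$ and $x_{I^c}=(Vx)_{I^c}$. Then $T_I(V)a=(Vx)_I$. This gives (iii), (iv), and the identity $\|T_I(V)a\|_2^2-\|a\|_2^2=\|Vx\|_2^2-\|x\|_2^2$, which gives (i). Part (ii) is Schur's formula.
\end{proof}

\subsection{Entropy and estimation}

For a random vector $X\in\C^n$, let $h(X)$ be its differential entropy minus $n\log(\pi e)$. A circular Gaussian vector with covariance $\Sigma$ then has $h=\log\det\Sigma$. Shannon entropy and mutual information are denoted by $H$ and $\mathcal I$. The mutual information of two complex variables is the supremum of the mutual informations of their quantizations by finite partitions into rectangles \cite{pinsker}.

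Suppose that $\E\|X\|_2^2<\infty$, and let $Z\sim\gamma^{\otimes n}$ be independent of $X$. Let $\mmse(X,s)$ be the least value of $\E\|X-\widehat X\|_2^2$ over all functions $\widehat X$ of $\sqrt sX+Z$. The identity of Guo, Shamai and Verd\'u \cite{gsv}, in complex form, reads
\begin{equation}\label{eq:immse}
h(\sqrt SX+Z)=\int_0^S\mmse(X,s)\,ds .
\end{equation}

\begin{lemma}\label{lem:scalar}
Let $n=1$ and $s>0$, and put $f_s(y)=\E(X\mid\sqrt sX+Z=y)$. Then $f_s$ is continuous and grows at most linearly. If $f_s(y)=ay+b$ for constants $a,b$, then $X-\E X$ is a rotation invariant Gaussian variable.
\end{lemma}

\begin{proof}
The density of $\sqrt sX+Z$ is $p(y)=\pi^{-1}\E e^{-|y-\sqrt sX|^2}$, and $\partial_{\bar y}\log p(y)=\sqrt sf_s(y)-y$. Jensen's inequality for the conditional law of $X$ gives
\[
|y-\sqrt sf_s(y)|^2\le-\log(\pi p(y))=O(1+|y|^2).
\]
If $f_s(y)=ay+b$, then $\log p$ is a multiple of $|y|^2$ plus a real affine function. The last claim follows by dividing characteristic functions.
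\end{proof}

Call a function of $y\in\C$ \emph{affine} if it is a linear combination of $1,y,\bar y$. Let $Z,Z'\sim\gamma$ be jointly circular Gaussian, and let $\Phi,\Psi\in L^2(\gamma)$ be orthogonal to the affine functions. Mehler's formula \cite{janson} gives
\begin{equation}\label{eq:mehler}
\big|\E\,\Phi(Z)\overline{\Psi(Z')}\big|\le|\E Z\bar Z'|^2\,\|\Phi\|_{L^2(\gamma)}\|\Psi\|_{L^2(\gamma)} .
\end{equation}

\section{Random swaps and the sine law}\label{sec:swap}

For $0\le\rho\le1$, define
\[
F(\rho):=(1+\rho zA)(1-\rho zA)^{-1}.
\]
By Lemma \ref{lem:schur}(ii), $F(\rho)_{II}=(1+T)(1-T)^{-1}$ with $T=T_I(\rho zA)$. A \emph{random $k$-tuple} is a uniform ordered tuple of $k$ distinct indices, independent of everything else.

\subsection{Local law}

The estimates in this subsection hold for every unitary $U$.

\begin{lemma}\label{lem:local}
Let $1\le y\le n/2$ and $\rho=1-y/n$. If $I$ is a random $2$-tuple, then
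\[
\E\min\{1,\|F(\rho)_{II}-1\|^2\}\le C/y .
\]
\end{lemma}

\begin{proof}
Put $G=(1-\rho zA)^{-1}$. Since $A$ is unitary, $(1-\rho^2)GG^*=G+G^*-1$. Hence, for every index $a$,
\[
(1-\rho^2)\sum_b|G_{ab}|^2=2\re G_{aa}-1\le|G_{aa}|^2 .
\]
Let $I=(a,b)$ and $T=T_I(\rho zA)$. Inverting the $2\times2$ matrix $1-T$ gives $T_{12}=(1-T_{22})G_{ab}/G_{aa}$. Averaging over $b$, we get
\[
\E|T_{12}|^2\le\frac4{(n-1)(1-\rho^2)}\le\frac8y ,
\]
and the same bound holds for $T_{21}$.

Given $I$, the swap $\tau$ of $a$ and $b$ satisfies $\tau\Pi\stackrel d=\Pi$. By Lemma \ref{lem:schur}(iv), $\tau T\stackrel d=T$. The off-diagonal entries of $\tau T$ are the diagonal entries of $T$, so $\E\|T\|_{\HS}^2\le32/y$. Finally, $\|F(\rho)_{II}-1\|\le4\|T\|$ when $\|T\|\le1/2$.
\end{proof}

The matrix $F(1/2)=1+2\sum_{m\ge1}(zA/2)^m$ is bounded. So the case $\rho=1/2$ and Parseval's identity in $z$ give
\begin{equation}\label{eq:powers}
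\E\sum_v|(A^m)_{vv}|^2\le C4^m,\qquad m\ge1 .
\end{equation}

\begin{lemma}\label{lem:moment}
We have
\[
\frac1{n^2}\,\E\sum_{\alpha,v}|g_\alpha(v)|^{5/2}\le C .
\]
Moreover, $\lambda_m$ is tight for each fixed $m$, uniformly in $U$.
\end{lemma}

\begin{proof}
Let $v$ be a uniform index and $\rho=1-y/n$. Set
\[
R:=\re F(\rho)_{vv}=\sum_\alpha p_y(\lambda_\alpha)|g_\alpha(v)|^2,\qquad
p_y(\lambda):=\frac{1-\rho^2}{n|1-\rho e^{i\lambda/n}|^2}.
\]
Then $R\ge0$, and $\E R=1$ by \eqref{eq:avg}. Lemma \ref{lem:local} therefore yields
\begin{equation}\label{eq:L1}
\E|R-1|=2\E(1-R)_+\le Cy^{-1/2}.
\end{equation}
For $|\lambda|\le y$ we have $p_y(\lambda)\ge1/(2y)$, and so
\[
2|R-1|\ge R\mathbf 1_{\{R\ge2\}}\ge\frac1{2y}\sum_{|\lambda_\alpha|\le y}|g_\alpha(v)|^2\mathbf 1_{\{|g_\alpha(v)|^2\ge4y\}} .
\]
Take expectations and use \eqref{eq:avg}. With $t=4y$, this gives
\[
\frac1n\E\sum_\alpha|g_\alpha(v)|^2\mathbf 1_{\{|g_\alpha(v)|^2\ge t\}}\le Ct^{-1/2}.
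\]
The same bound is trivial for $t<4$ and for $t>n$, and the left side is always at most $1$. Integration against $t^{-3/4}dt$ proves the first claim.

For the second claim, average \eqref{eq:L1} over $v$. We find that $\sum_\alpha p_y(\lambda_\alpha)\ge1/2$ with probability at least $1-Cy^{-1/2}$. If $|\lambda_m|>L$, this sum is at most $Cm/y+Cy\sum_{|\lambda_\alpha|>L}\lambda_\alpha^{-2}$. The last term has mean at most $Cy/L$. It remains to take $y$ large and then $L$ large.
\end{proof}

\subsection{Gaussian eigenvectors}

An approximate eigenvector carries information about $\sigma$, and this forces it to have large entropy. We show that only a Gaussian profile allows that much entropy.

\begin{proposition}\label{prop:gauss}
Suppose that $\Delta(U)\ge\delta n$ and $\|U-\overline U\|_{\HS}^2\ge\delta n$. Let $\mu$ be a law on $\C$ with mean $0$ and second moment $1$, and let $\varepsilon_n\to0$. Suppose that, for infinitely many $n$, with probability at least $1/\log n$ there is $x\in\C^n$ with
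\[
\|Ax-x\|_2\le\varepsilon_n\sqrt n,\qquad W_2(\mu_x,\mu)\le\varepsilon_n .
\]
Then $\mu=\gamma$.
\end{proposition}

\begin{proof}
We work along these $n$, condition on the stated event, and choose $x$ as a function of $\sigma$. Then $H(\sigma)=\log n!-o(n)$. By \eqref{eq:powers}, we still have
\begin{equation}\label{eq:powers2}
\E\sum_v|(A^m)_{vv}|=o(n)\qquad\text{for each fixed }m\ne0 .
\end{equation}
Fix $\rho\in(0,1)$, let $Z_0\sim\gamma^{\otimes n}$ be independent of $\sigma$, and put
\[
X:=x+\sqrt{1-\rho^2}\,(1-\rho A)^{-1}Z_0 .
\]
Given $\sigma$, this vector is Gaussian with covariance $\Sigma=\sum_{m\in\mathbb Z}\rho^{|m|}A^m$.

Let $\mathsf x\sim\mu$. Let $\zeta,\zeta'\sim\gamma$ be jointly circular Gaussian with correlation $\rho$, independent of $\mathsf x$. Put $\mathsf X=\mathsf x+\zeta$ and $\mathsf X'=\mathsf x+\zeta'$. The law of $\mathsf X$ does not depend on $\rho$.

By \eqref{eq:powers2}, on average over $v$, the numbers $\Sigma_{vv}=(A\Sigma A^*)_{vv}$ tend to $1$ and $(A\Sigma)_{vv}$ tends to $\rho$. The average of a Lipschitz function over the pairs $(X_v,(AX)_v)$ is an $O(n^{-1/2})$-Lipschitz function of $Z_0$. By Gaussian concentration, the empirical law of these pairs therefore converges in probability to the law of $(\mathsf X,\mathsf X')$. Second moments also converge, and $UX$ is a rearrangement of $AX$. Hence
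\begin{equation}\label{eq:marginals}
\E\mu_X\ \text{ and }\ \E\mu_{UX}\ \text{ converge in $W_2$ to the law of }\mathsf X .
\end{equation}

\emph{Step 1: a lower bound for $h(X)$.} Fix a finite partition of $\C$ into rectangles. For cells $a,b$, let $n_{ab}$ be the number of $j$ with $(UX)_j\in a$ and $X_{\sigma(j)}\in b$. Given $X$, the number of permutations that produce a given table $(n_{ab})$ is
\[
\frac{\prod_an_{a\cdot}!\,\prod_bn_{\cdot b}!}{\prod_{a,b}n_{ab}!}=n!\exp\big(-n\mathcal J+O(\log n)\big).
\]
Here dots denote sums, and $\mathcal J$ is the mutual information of the law $(n_{ab}/n)$. There are polynomially many tables, so $H(\sigma\mid X)\le\log n!-n\E\mathcal J+O(\log n)$.

Since $(UX)_j=(AX)_{\sigma(j)}$, the normalized table converges to the quantized law of $(\mathsf X',\mathsf X)$. Taking the supremum over partitions, we obtain
\[
\liminf_n\frac{\mathcal I(\sigma;X)}n\ge\mathcal I(\mathsf X;\mathsf X')\ge h(\mathsf X')-h(\mathsf X'-\mathsf X)=h(\mathsf X)-\log(2-2\rho).
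\]
Expanding $\log\det(1-\rho A)$ in powers of $A$ and using \eqref{eq:powers2} gives
\[
h(X\mid\sigma)=\E\log\det\Sigma=n\log(1-\rho^2)+o(n).
\]
As $h(X)=h(X\mid\sigma)+\mathcal I(\sigma;X)$, we conclude that
\begin{equation}\label{eq:entlower}
\liminf_n\frac{h(X)}n\ge h(\mathsf X)-\log\frac2{1+\rho}.
\end{equation}

\emph{Step 2: two estimators.} Assume that $\mu\ne\gamma$. Fix $s>0$, let $f=f_s$ be the function of Lemma \ref{lem:scalar} for $\mathsf X$, and put $Y=\sqrt sX+Z$ with an independent $Z\sim\gamma^{\otimes n}$. We apply $f$ to vectors coordinatewise.

The vector $UZ$ is also standard Gaussian. So, by \eqref{eq:marginals}, each of $f(Y)$ and $U^*f(UY)$ estimates $X$ with mean square error $n\mmse(\mathsf X,s)+o(n)$. Using their average as an estimator, the parallelogram law gives
\begin{equation}\label{eq:para}
\mmse(X,s)\le n\mmse(\mathsf X,s)-\tfrac14\E\|Uf(Y)-f(UY)\|_2^2+o(n).
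\end{equation}

Suppose first that $f$ is not affine. For $\xi\in\C$, let $a(\xi)$ be the distance in $L^2(\gamma)$ from $f(\sqrt s\xi+\cdot)$ to the affine functions. The function $a$ is continuous and positive. Condition on $X$, and put $a_v=a(X_v)$ and $b_j=a((UX)_j)$. Project $Uf(Y)-f(UY)$ orthogonally to the affine functions of $Z$. The correlation of $(UZ)_j$ and $Z_v$ is $U_{jv}$, so \eqref{eq:mehler} gives
\begin{align*}
\E_Z\|Uf(Y)-f(UY)\|_2^2
&\ge\sum_va_v^2+\sum_jb_j^2-2\sum_{j,v}|U_{jv}|^3a_vb_j\\
&\ge\sum_va_v^2\Big(1-\sum_j|U_{jv}|^4\Big).
\end{align*}
The second line uses $2|U_{jv}|^3a_vb_j\le|U_{jv}|^4a_v^2+|U_{jv}|^2b_j^2$. The brackets lie in $[0,1]$ and sum to $\Delta(U)\ge\delta n$. Since $\E\|X\|_2^2\le3n$, the expected number of $v$ with $|X_v|^2>6/\delta$ is at most $\delta n/2$. Thus the expectation in \eqref{eq:para} is at least $\frac{\delta n}2\min\{a(\xi)^2:|\xi|^2\le6/\delta\}$.

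Suppose next that $f(y)=\beta_0+\beta_1y+\beta_2\bar y$. Lemma \ref{lem:scalar} and $\mu\ne\gamma$ imply that $\beta_2\ne0$. Given $X$, the vector $Uf(Y)-f(UY)$ is a constant plus $\beta_2(U-\overline U)\overline Z$. So the expectation in \eqref{eq:para} is at least $|\beta_2|^2\delta n$.

In both cases we obtain a positive measurable function $\kappa(s)$, independent of $\rho$, such that
\begin{equation}\label{eq:gain}
\limsup_n\frac{\mmse(X,s)}n\le\mmse(\mathsf X,s)-\kappa(s).
\end{equation}

\emph{Step 3: comparison.} We have $h(X)+n\log S\le h(\sqrt SX+Z)$ and $\mmse(X,s)\le3n$. Hence \eqref{eq:immse}, \eqref{eq:gain} and Fatou's lemma give
\[
\limsup_n\frac{h(X)}n\le h\big(\mathsf x+\sqrt{1+1/S}\,\zeta\big)-\int_0^S\kappa(s)\,ds .
\]
As $S\to\infty$, the first term tends to $h(\mathsf X)$, by \eqref{eq:immse} applied to $\mathsf x$. Comparison with \eqref{eq:entlower} yields $\int_0^\infty\kappa\le\log\frac2{1+\rho}$. This is false for $\rho$ close to $1$.
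\end{proof}

\begin{corollary}\label{cor:joint}
Suppose that $\Delta(U)\ge\delta n$, and fix $m$. The empirical law of $(g_1(v),\dots,g_m(v))$, $v\in[n]$, converges in probability to $\gamma^{\otimes m}$.
\end{corollary}

\begin{proof}
Fix a unit vector $c\in\C^m$ and put $x=\sum_{\alpha\le m}c_\alpha g_\alpha$. By considering characteristic functions, it suffices to prove that $\mu_x\to\gamma$ in probability.

The law $\mu_x$ has second moment $1$. Its moment of order $5/2$ is tight, by Lemma \ref{lem:moment} and \eqref{eq:avg}. So $\mu_x$ is tight for the $W_2$ topology. Its mean tends to $0$ in probability, by \eqref{eq:avg} and the identity $\sum_\alpha|n^{-1}\sum_vg_\alpha(v)|^2=1$. Also $\|zAx-x\|_2\le|\lambda_m|/\sqrt n$. Finally,
\[
\|zU-\overline{zU}\|_{\HS}^2=2n-2\re(z^2\tr U^TU).
\]
Hence the event $\mathcal Z$ that this quantity is at least $\delta'n$ has probability at least $1-C\sqrt{\delta'}$.

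Suppose that $\mu_x$ does not converge to $\gamma$, and take $\delta'\le\delta$ small. Along a subsequence, the law of $\mu_x$ conditioned on $\mathcal Z$ has a limit whose support contains some $\mu\ne\gamma$. This $\mu$ has mean $0$ and second moment $1$. If $\varepsilon_n\to0$ slowly enough, then with probability at least $1/\log n$ the event $\mathcal Z$ holds, $W_2(\mu_x,\mu)\le\varepsilon_n$, and $\|zAx-x\|_2\le\varepsilon_n\sqrt n$. By Fubini's theorem, the same is true for some deterministic $z=z_n$. This contradicts Proposition \ref{prop:gauss} for the matrices $z_nU_n$.
\end{proof}

\subsection{Sampling estimate}

For $\rho=1-y/n$ with $1\le y\le n/2$, the spectral theorem gives
\begin{equation}\label{eq:decomp}
F(1)=F(\rho)+\sum_\alpha\psi(\lambda_\alpha)g_\alpha g_\alpha^*,\qquad
\psi(\lambda):=\frac1n\Big(\frac{1+e^{i\lambda/n}}{1-e^{i\lambda/n}}-\frac{1+\rho e^{i\lambda/n}}{1-\rho e^{i\lambda/n}}\Big).
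\end{equation}
For $0<|\lambda|\le\pi n$, direct estimates give
\begin{equation}\label{eq:psi}
|\psi(\lambda)|\le C\min\{|\lambda|^{-1},y\lambda^{-2}\},\qquad|\psi(\lambda)-2i/\lambda|\le C/y .
\end{equation}
In the next lemma, $\Xi(T_I(zA))$ is rescaled by its own dimension $k$.

\begin{lemma}\label{lem:sample}
Let $I$ be a random $k$-tuple and let $f\in C_c(\R)$. Then
\[
\Xi(zA)[f]-\Xi(T_I(zA))[f]\to0
\]
in probability as $n\to\infty$ and then $k\to\infty$, uniformly over all unitary $U$.
\end{lemma}

\begin{proof}
Take $y=k^4$ and fix $L\ge1$. We estimate the terms of \eqref{eq:decomp} on $I\times I$.

By Lemma \ref{lem:local}, all entries of $F(\rho)_{II}-1$ are at most $k^{-1/2}$ in modulus, with probability at least $1-C/k$. In that case $\|F(\rho)_{II}\|\le1+\sqrt k$.

Let $W$ be the part of the sum in \eqref{eq:decomp} with $|\lambda_\alpha|>L$. By \eqref{eq:avg} and \eqref{eq:psi}, $\E\|W\|_{\HS}^2\le Cn^2/L$. So the off-diagonal part of $W_{II}$ has mean square Hilbert--Schmidt norm at most $Ck^2/L$. For the diagonal, use $|g|^2\le k^{1/2}+k^{-1/8}|g|^{5/2}$ and $\int_{L<|\lambda|\le\pi n}|\psi|\le C\log k$. Together with \eqref{eq:avg} and Lemma \ref{lem:moment}, these give
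\[
\E\max_{v\in I}|W_{vv}|\le C(k^{1/2}+k^{7/8})\log k=o(k).
\]

Now consider the indices with $|\lambda_\alpha|\le L$. Their number, the values $1/\lambda_\alpha$, and the moments $n^{-1}\sum_v|g_\alpha(v)|^{5/2}$ are tight. By the weak law of large numbers, the Gram matrix of the vectors $k^{-1/2}(g_\alpha)_I$ tends to the identity in probability. Let $w_\alpha$ be their orthonormalization. By \eqref{eq:psi}, we have shown that
\[
\Big\|\frac{F(1)_{II}}{2ik}-\sum_{|\lambda_\alpha|\le L}\frac{w_\alpha w_\alpha^*}{\lambda_\alpha}\Big\|\to0
\]
in probability as $n\to\infty$, then $k\to\infty$, and then $L\to\infty$.

Both matrices are Hermitian. The eigenvalues of the first are
\[
\frac1{2k}\cot\frac{\lambda'}{2k}=\frac1{\lambda'}+O(1/k),\qquad\lambda'\in\Xi(T_I(zA))\cap(-\pi k,\pi k].
\]
By Weyl's inequality, they can be paired within $o(1)$ with the numbers $1/\lambda_\alpha$ and zeros. The function $u\mapsto f(1/u)$ is uniformly continuous and vanishes near $0$. The number of pairs on which it does not vanish is tight, by \eqref{eq:avg}. The lemma follows.
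\end{proof}

\subsection{Proof of Theorem \ref{thm:perm}}

\begin{proof}
The assertion on eigenvectors is Corollary \ref{cor:joint}. Fix $k\ge2$, let $I$ be a random $k$-tuple, and let $T$ be any subsequential limit in law of $T_I(zA)\in U(k)$.

We first show that the law of $T$ is invariant under unitary conjugation. In \eqref{eq:decomp}, the matrix $F(\rho)_{II}$ is close to $1$ for large $y$, by Lemma \ref{lem:local}. The terms with $|\lambda_\alpha|>L$ have expected total norm at most $Cky/L$ on $I\times I$. The number of remaining terms has mean $L/\pi$. Choosing $y$, $L$ and $m$ large in this order, we get
\[
F(1)_{II}=1+\sum_{\alpha\le m}\psi(\lambda_\alpha)(g_\alpha)_I(g_\alpha)_I^*
\]
up to an error that is arbitrarily small in probability. The coefficients $\psi(\lambda_\alpha)$ are tight. By Corollary \ref{cor:joint}, conditionally on $(\Pi,z)$, the vectors $(g_\alpha)_I$ are asymptotically independent standard Gaussian vectors in $\C^k$. Thus $F(1)_{II}$ is tight, and all its limit laws are conjugation invariant. The same holds for $T$, since $T_I(zA)=(F(1)_{II}-1)(F(1)_{II}+1)^{-1}$.

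By Lemma \ref{lem:schur}(iv), we also have $\tau T\stackrel d=T$ for a swap $\tau$. So the law of $T$ is invariant under left multiplication by all conjugates of $\tau$. These are the reflections $1-2aa^*$ with $\|a\|_2=1$. Products of two reflections include every conjugate of $\operatorname{diag}(e^{i\theta},e^{-i\theta},1,\dots,1)$, and those matrices generate $SU(k)$.

Let $\varphi$ be uniform on $[0,2\pi]$ and independent of everything else. The matrix $e^{i\varphi/k}T$ has a left $SU(k)$-invariant law and a uniform determinant, so it is Haar distributed on $U(k)$. By Dyson's theorem,
\[
\Xi(T_I(zA))+\varphi=\Xi\big(e^{i\varphi/k}T_I(zA)\big)
\]
converges in law to $\Sine$ as $n\to\infty$ and then $k\to\infty$. Lemma \ref{lem:sample}, applied to $f(\cdot+\varphi)$, shows that $\Xi(zA)+\varphi$ converges to $\Sine$ as well.

Given $\Pi$, the law of $\Xi(zA)$ is translation invariant. Hence $\Xi(zA)$ itself converges in law to $\Sine$, and Lemma \ref{lem:ergodic} gives the conditional statement.
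\end{proof}

\section{Bond elimination and the sharp threshold}\label{sec:elim}

In this section $\mathcal A:=D\Pi U$. We reveal the nonzero entries of $D\Pi$ in a random order and take a Schur complement after each step.

\subsection{Conservation of $\Delta$}

Let $S$ be a $k\times k$ unitary matrix. Choose a row $j$, a column $i$ and an angle $\phi$, independently and uniformly. Put $t=S_{ji}$. Let $c$ be column $i$ and $r$ be row $j$, both with the entry $t$ removed. Let $B$ be the matrix left after deleting this row and column. Feeding output $j$ into input $i$ with phase $e^{i\phi}$ produces the unitary matrix
\begin{equation}\label{eq:step}
S':=B+\omega\,cr,\qquad\omega:=\frac{e^{i\phi}}{1-te^{i\phi}} .
\end{equation}

\begin{lemma}\label{lem:step}
Put $\Delta=\Delta(S)$ and $\eta=\Delta(S)-\Delta(S')$. Then
\[
|\E\eta|+\E\eta^2\le C(\Delta+\Delta^2)/k^2 .
\]
\end{lemma}

\begin{proof}
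Write $p_{ab}=|S_{ab}|^2$, $p=|t|^2$, $q=\sum_a|c_a|^4$ and $q'=\sum_b|r_b|^4$. With sums over $a\ne j$ and $b\ne i$, define
\[
\ell=\sum p_{ab}\overline{S_{ab}}\,c_ar_b,\qquad
N=\sum p_{ab}|c_ar_b|^2,\qquad
m=\sum\overline{S_{ab}}\,c_ar_b|c_ar_b|^2 .
\]
The Cauchy--Schwarz inequality gives $|m|\le\sqrt N\le1$. Expanding the fourth powers of the entries of \eqref{eq:step}, we get
\begin{equation}\label{eq:expand}
\eta=1-q-q'-p^2+4\re(\omega\ell)+O(|\omega|^2N)+4\re(|\omega|^2\omega m)+|\omega|^4qq' .
\end{equation}
If $p=1$, then $\eta=0$. If $p<1$, the power series of $\omega$ in $e^{i\phi}$ gives $\E_\phi\omega=0$ and $\E_\phi|\omega|^2=1/(1-p)$.

\emph{Pairs with $1/2<p<1$.} Put $s=1-p=\|c\|_2^2=\|r\|_2^2$. Then $1-q-q'-p^2=O(s)$ and $\|\omega cr\|_{\HS}=|\omega|s\le2$. The matrix $(p_{ab}^{3/2})$ has row and column sums at most $1$, so $|\ell|\le s$. The last three terms of \eqref{eq:expand} are $O(|\omega|^2s^2)$. Hence $|\E_\phi\eta|+\E_\phi\eta^2\le Cs$. The sum of $s$ over these pairs $(i,j)$ is at most $2\Delta$.

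\emph{Pairs with $p\le1/2$.} Now $\omega$ is bounded, and
\[
|\omega|^4=1+O(|t|),\qquad\E_\phi|\omega|^4=1+O(p),\qquad\E_\phi|\omega|^2\omega=O(|t|).
\]
Put $\delta_i=1-\sum_ap_{ai}^2$ and $\delta_j'=1-\sum_bp_{jb}^2$, with sums over all indices. Then
\[
1-q-q'-p^2+qq'=\delta_i\delta_j'+O(p).
\]
It follows from \eqref{eq:expand} that
\[
|\E_\phi\eta|+\E_\phi\eta^2\le C\big(\delta_i\delta_j'+p+N+|\ell|^2\big).
\]
We sum this over the pairs with $p\le1/2$. For the first three terms,
\[
\sum\delta_i\delta_j'\le\Delta^2,\qquad\sum p\le2\Delta,\qquad\sum N\le\sum_{a,b}p_{ab}(1-p_{ab})^2\le\Delta .
\]
For the last term, let $R_{ab}=(1-p_{ab})S_{ab}$, so that $\|R\|_{\HS}^2\le\Delta$. Restoring the terms with $a=j$ or $b=i$ changes $\ell$ by $O(|t|)$. Thus
\[
\ell=\big(S(S-R)^*S\big)_{ji}+O(|t|)=-(SR^*S)_{ji}+O(|t|),
\]
and so $\sum|\ell|^2\le C\Delta$. Division by the number $k^2$ of pairs completes the proof.
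\end{proof}

Starting from $S_n=U$, iterate \eqref{eq:step} to obtain $S_{n-1},S_{n-2},\dots$. Rows and columns keep their original labels.

\begin{corollary}\label{cor:conserve}
There is an absolute constant $C_0$ with the following property. If $\Delta:=\Delta(U)\ge1$ and $K:=\lceil C_0\Delta\rceil\le n$, then
\[
\mathbb P\big(\Delta(S_K)<\Delta/2\big)\le4/\Delta .
\]
\end{corollary}

\begin{proof}
Stop the process at dimension $K$, or as soon as $|\Delta(S_k)-\Delta|>\Delta/2$. By Lemma \ref{lem:step}, the total absolute drift and the variance of the martingale part are both at most $C\Delta^2\sum_{k>K}k^{-2}$. This is at most $\Delta/4$ if $C_0$ is large. If the stopped process deviates from $\Delta$ by more than $\Delta/2$, its martingale part therefore exceeds $\Delta/4$ in modulus. Apply Chebyshev's inequality.
\end{proof}

\subsection{Periodic orbit estimate}

\begin{lemma}\label{lem:orbit}
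Let $M\ge1$, $\varepsilon=1/(800M)$ and $\Delta(U)\le M$. For large $n$, with probability at least $\varepsilon/3$ over $\Pi$, there is an integer $\ell\in[\varepsilon n,2\varepsilon n]$ such that
\[
\E_D|\tr\mathcal A^\ell|\ge\ell/2 .
\]
\end{lemma}

\begin{proof}
The entries with $|U_{jv}|^2>1/2$ lie in distinct rows and columns. Reordering the rows of $U$ does not change the law of $\Pi U$, so we may assume that these entries are on the diagonal. Then $1-|U_{vv}|^2\le2(1-\sum_j|U_{jv}|^4)$ for every $v$, and hence $\sum_v(1-|U_{vv}|^2)\le2M$.

Let $J$ be the cycle of $\sigma$ through a uniform index. Its size $\ell$ is uniform on $[n]$, and given $\ell$ it is a uniform subset. By Markov's inequality, with probability at least $\varepsilon/3$,
\[
\varepsilon n\le\ell\le2\varepsilon n\qquad\text{and}\qquad\sum_{v\in J}(1-|U_{vv}|^2)\le\frac1{100}.
\]
Fix such $\sigma$ and $J$. View $\tr\mathcal A^\ell$ as a polynomial in the phases $D_{vv}$. The coefficient of $\prod_{v\in J}D_{vv}$ is
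\[
\ell\sum_\kappa\prod_{v\in J}U_{\sigma^{-1}\kappa(v),\,v},
\]
where $\kappa$ runs over the cyclic permutations of $J$. The term $\kappa=\sigma|_J$ has modulus $\prod_{v\in J}|U_{vv}|\ge0.99$.

Let $O$ be the matrix of moduli of the entries of $U_{JJ}$, with its diagonal set to zero. Then $\|O\|_{\HS}\le1/10$. Decomposing $\sigma^{-1}\kappa$ into cycles shows that the remaining terms have total modulus at most
\[
\exp\Big(\sum_{m\ge2}\frac{\tr O^m}m\Big)-1\le\exp\Big(\sum_{m\ge2}\frac{10^{-m}}m\Big)-1<0.01 .
\]
So the coefficient has modulus at least $\ell/2$. The $L^1$ norm of a function on the torus dominates each Fourier coefficient, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

\begin{proof}
Given $\Pi$, the law of $\Xi(\mathcal A)$ is translation invariant. So the last assertion of the theorem follows from Lemma \ref{lem:ergodic}.

\emph{Sufficiency.} Let $\Delta=\Delta(U_n)\to\infty$ and $K=\lceil C_0\Delta\rceil$. For those $n$ with $K>n$, Theorem \ref{thm:perm} applies directly. We may therefore assume that $K\le n$.

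Run the elimination to the end. At each step, set $\sigma(j)=i$ and $D_{ii}=e^{i\phi}$. This produces $(D,\Pi)$ with the correct law, independent of the order in which the columns are removed. Let $J$ be the set of column labels of $S_K$. By Lemma \ref{lem:schur}(iii),
\[
\mathcal A':=T_J(\mathcal A)=D'\Pi'S_K ,
\]
where $D'\Pi'$ records the last $K$ steps. Given the earlier steps, $\Pi'$ is a uniform permutation matrix and $D'$ has independent uniform phases.

By Corollary \ref{cor:conserve}, $\Delta(S_K)\ge K/(4C_0)$ with probability $1-o(1)$. Theorem \ref{thm:perm} holds for every admissible sequence, and hence uniformly over admissible matrices. Since $K\to\infty$, it follows that $\Xi(\mathcal A')$ converges in law to $\Sine$.

Let $I$ be a uniform $k$-tuple from $J$. It is also a uniform $k$-tuple from $[n]$, independent of $\mathcal A$, and $T_I(\mathcal A')=T_I(\mathcal A)$. Apply Lemma \ref{lem:sample} to both $\mathcal A$ and $\mathcal A'$, and let $k\to\infty$. We get $\Xi(\mathcal A)[f]-\Xi(\mathcal A')[f]\to0$ in probability for every $f\in C_c(\R)$. Thus $\Xi(\mathcal A)$ converges in law to $\Sine$.

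\emph{Necessity.} Suppose that $\Xi(\mathcal A)$ converges to $\Sine$, while $\Delta(U_n)\le M$ along a subsequence. By Lemmas \ref{lem:ergodic} and \ref{lem:orbit}, we can fix deterministic permutations and integers $\ell=\ell_n$ such that, along a further subsequence,
\[
\Xi(\mathcal A)\to\Sine\text{ in law},\qquad\ell/n\to\theta\ge\varepsilon,\qquad\E_D|\tr\mathcal A^\ell|\ge\varepsilon n/2 .
\]
Let $\chi(\lambda)=(1-|\lambda|/R)_+$, so that $\int\chi=R$. By periodicity,
\[
\tr\mathcal A^\ell=\frac1R\int_0^{2\pi n}\sum_{\lambda\in\Xi(\mathcal A)}\chi(\lambda-u)e^{i\ell\lambda/n}\,du .
\]
Translation invariance of the law of $\Xi(\mathcal A)$ now gives
\[
\frac\varepsilon2\le\frac{2\pi}R\,\E_D\Big|\sum_{\lambda\in\Xi(\mathcal A)}\chi(\lambda)e^{i\ell\lambda/n}\Big| .
\]
The nonnegative variables $\Xi(\mathcal A)[\chi]$ converge in law and have the same mean as their limit. They are therefore uniformly integrable, and we may pass to the limit. Using \eqref{eq:sinevar}, we obtain
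\[
\frac\varepsilon2\le\frac{2\pi}R\,\E\big|\Sine[\chi e^{i\theta\,\cdot}]\big|\le\frac C{\varepsilon R}+\frac C{\sqrt R}.
\]
This fails for large $R$. Hence $\Delta(U_n)\to\infty$.
\end{proof}

\section*{Declaration of AI use}
This manuscript, including its proofs, was produced by an AI system. It has not been checked by a human referee.

\end{document}
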